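\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}

\title{Bounds with optimal exponent on torsion of elliptic curves over a number field with values in cyclotomic fields}
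\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Let $S$ be a set of primes, each lying below an unramified place of $K$ at which $E$ is semistable. We show that the $S$-primary torsion subgroup of $E(K(\mu_{S^\infty}))$ has order at most $C(\varepsilon)d^{2+\varepsilon}$. The constant is independent of $K$, $E$ and $S$, and the exponent $2$ is optimal. The same bound holds, with no condition on $K$ or $E$, for every subgroup scheme $\mu_M\times\Z/N\Z$ of $E$.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $d$ and $E$ an elliptic curve over $K$. For a set $S$ of primes, let $\mu_{S^\infty}$ be the group of roots of unity whose orders are products of primes in $S$. We write $\mu_\infty$ for the group of all roots of unity. By a theorem of Ribet \cite{Ri1}, the group $E(K(\mu_\infty))_\tors$ is finite.

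\begin{question}
How fast can the torsion of $E$ over cyclotomic extensions of $K$ grow with $d$?
\end{question}

\noindent
Over a $p$-adic field $k$, Imai \cite{Im} proved that an abelian variety with potentially good reduction has finite torsion over $k(\mu_{p^\infty})$. Kubo and Taguchi \cite{KT} extended this to the field $k(\sqrt[p^\infty]{k})$ generated by all $p$-power roots of elements of $k$. Ozeki \cite{Oz1} made their theorem uniform for CM abelian varieties. He later obtained explicit bounds for CM abelian varieties, including global ones over $K(\mu_\infty)$ \cite{Oz2}. Chou \cite{Ch} determined the groups $E(\Q(\mu_\infty))_\tors$ for elliptic curves over $\Q$.

Any answer to the Question bounds $E(K)_\tors$ as well. Merel \cite{Me} bounded this group in terms of $d$, and Yap \cite{Ya} has given a new proof for prime torsion. The explicit bounds of Oesterl\'e and Parent \cite{Pa1} are exponential in $d$. Hindry and Silverman \cite{HS2} obtained $O(d\log d)$ when $j(E)$ is integral. There are also polynomial bounds which involve the Szpiro ratio (cf.\ \cite{GG}).

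In this paper we determine the exponent of growth at the unramified semistable primes. No assumption is made on the endomorphisms, the height or the Szpiro ratio of $E$.

\begin{theorem}\label{Main}
For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ such that the following holds. Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Let $S$ be a set of primes, finite or not. Assume that each $p\in S$ lies below a place of $K$ which is unramified over $p$ and at which $E$ has semistable reduction. Then the $S$-primary torsion satisfies
$$\sharp E(K(\mu_{S^\infty}))[S^\infty]\le C(\varepsilon)\,d^{2+\varepsilon}.$$
\end{theorem}

The same proof gives a statement without local conditions.

\begin{theorem}\label{Level}
If an elliptic curve over a number field $K$ of degree $d$ has a $K$-subgroup scheme isomorphic to $\mu_M\times\Z/N\Z$, then $MN\le C(\varepsilon)\,d^{2+\varepsilon}$.
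\end{theorem}

The exponent $2$ cannot be lowered in either theorem. Take $E\colon y^2=x^3-x$, a prime $p=\mathfrak p\bar{\mathfrak p}$ which splits in $\Z[i]$, and $K=\Q(i,E[\mathfrak p])$. Then $d\le2(p-1)$, the places of $K$ above $\bar{\mathfrak p}$ are unramified, and $E[p]\simeq\mu_p\times\Z/p\Z$.

\begin{corollary}\label{Cor}
{\rm (1)} Suppose that every prime lies below an unramified place of $K$, as happens when $d\ge3$ and the discriminant of $K$ is squarefree. Then $\sharp E(K(\mu_\infty))_\tors\le C(\varepsilon)d^{2+\varepsilon}$ for every semistable elliptic curve $E$ over $K$.

\noindent{\rm (2)} If $p\ge5$ lies below an unramified place of $K$ at which $E$ is semistable, then $\sharp E(K(\sqrt[p^\infty]{K}))[p^\infty]\le C(\varepsilon)d^{4+\varepsilon}$.
\end{corollary}

The proof compares two estimates for the height of a point of degree $d\le N^{1-\varepsilon}$ on $X_1(N)$. The lower bound is about $Nn/d$ when $E$ has a cyclic isogeny of degree $n$. It comes from Fourier analysis of local heights, in the spirit of Hindry and Silverman \cite{HS1}. The upper bound is about $Nd$, and is the main part of the paper. Kato's theorem gives a relation among the Hecke translates of the sum of the conjugates of the point. We show that for larger heights the N\'eron--Tate pairings between these translates are not negative enough to allow this relation.

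This argument descends from the method of Dem'janenko and Manin \cite{Ma}. The closest earlier work known to us is that of Parent \cite{Pa2}, who bounds the heights of quadratic points on $X_0(p)$ by means of the winding quotient and Mumford's inequality \cite{Mu}. We also use divisors on the square of a curve as in Vojta \cite{Vo}, the slope method of Bost \cite{Bo}, and a variant of Edixhoven's characterization of modular curves by Hecke stability \cite{Ed}. The use of Selberg's spectral gap is suggested by Abramovich's bound on gonality \cite{Ab}.

\vspace{5mm}
\noindent{\bf Notation :}
Implied constants depend at most on the small positive parameters $\varepsilon$ and $\eta$, and $o(\cdot)$ refers to $N\to\infty$. The symbol $\sum_v$ denotes a sum over the places of a sufficiently large number field $L$, with weights $[L_v:\Q_v]/[L:\Q]$. The absolute value $|\cdot|_v$ on the completed algebraic closure $\C_v$ of $L_v$ extends a standard one on $\Q$. We put $h(t)=\sum_v\log\|(1,t)\|_v$, using the maximum norm at finite places and the Euclidean norm at infinite places. We set $h(E)=h(j(E))$.

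\section{Proof}

\subsection{Some technical tools}

\paragraph{Local heights on $E$.}
Suppose that $v$ is infinite or $|j(E)|_v>1$. Fix an isomorphism $E(\C_v)\simeq\C_v^\times/q^\Z$ with $|q|_v<1$ as small as possible. Put $h_v=-\log|q|_v$, and define $a_v\colon E(\C_v)\to\R/\Z$ by $a_v(u)=\log|u|_v/\log|q|_v$. At the other places put $h_v=0$ and $a_v=0$. Then $\sum_vh_v=h(E)+O(1)$.

\begin{lemma}\label{weight}
Let $G\subset E(L)$ be a subgroup of order $n\ge2$. For every homomorphism $\xi\colon G\to\R/\Z$, the places with $a_v|_G=\xi$ contribute $O((h(E)+\log n)/n)$ to $\sum_vh_v$.
\end{lemma}

\begin{proof}
Write the N\'eron local height as $\lambda_v=\frac12h_vB_2(a_v)+r_v$, where $B_2(t)=\sum_{m\ne0}e^{2\pi imt}/(2\pi^2m^2)$ (cf.\ \cite[Chapter VI]{Si}). For a function $f$, put $\hat f=\sum_{P\in G\smallsetminus\{0\}}f(P)e^{-2\pi i\xi(P)}$. We first show that $\sum_v\hat r_v\ge-O(\log n)$.

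Suppose $v\mid p$. The function $r_v$ is supported on the formal group of a semistable model, where it equals $-\log|z|_v$ for a formal parameter $z$. On $G\smallsetminus\{0\}$ it vanishes if $p\nmid n$, and it is at most $\log p/(p-1)$ in any case. For $t>0$, the set $\{r_v>t\}\cup\{0\}$ is a subgroup, and the sum of a character over a finite group is non-negative. Hence $\hat r_v=0$ for $p\nmid n$, and $\hat r_v\ge-\log p/(p-1)$ for $p\mid n$.

Suppose $v\mid\infty$, and write $E(\C)=\C/(\Z+\tau\Z)$ with $\tau$ reduced. Then $r_v$ is the value at $\rho=1$ of
$$r_{v,\rho}(z)=\sum_{m\in\Z}\psi_\rho(z+m\tau),\qquad \psi_\rho(z)=\sum_{k\ge1}\frac{\rho^k}{k}e^{-2\pi k|\mathrm{Im}\,z|}\cos(2\pi k\,\mathrm{Re}\,z).$$
Take $\rho=1-n^{-2}$. The function $r_{v,\rho}$ is positive definite, and $r_{v,\rho}(0)\ll\log n$. Non-zero points of $G$ are at distance $\gg1/n$ from the lattice, so $r_v-r_{v,\rho}=O(1/n)$ at these points. Thus $\hat r_v\ge-O(\log n)$.

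Since $\sum_v\lambda_v(P)=0$ for torsion points $P\neq0$, we have
$$0=\sum_v\hat\lambda_v=\frac n{4\pi^2}\sum_vh_v\sum_{m\ne0,\ ma_v|_G=\xi}\frac1{m^2}-\frac1{12}\sum_vh_v+\sum_v\hat r_v .$$
Keeping only the terms with $m=1$ gives the lemma.
\end{proof}

\begin{lemma}\label{spread}
Let $P\in E(K)$ have order $N$. Assume that $d\le N^{1-3\eta}$ and that $N$ is large in terms of $\eta$.

\noindent{\rm (1)} We have $h(E)\gg N^{3\eta}$, and each place of $K$ contributes $O(h(E)/N)$ to $\sum_vh_v$.

\noindent{\rm (2)} The places which divide $N\infty$, or at which $a_v(P)$ has order less than $N^{3/4}$, contribute $o(h(E))$. In particular $j(E)$ is not integral, and $E$ has no complex multiplication.
\end{lemma}

\begin{proof}
Apply Lemma \ref{weight} to $G=\Z P$. There are at most $d$ infinite places, and they contribute $\gg1$. Hence $h(E)+\log N\gg N/d$, and (1) follows. There are $O(d\log N)$ places dividing $N\infty$, and $O(N^{4/5})$ characters of $G$ of order less than $N^{3/4}$. This gives (2).
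\end{proof}

\paragraph{Heights on $X_1(N)$.}
From now on $N$ is large. Let $Y=Y_1(N)$ be the moduli curve over $\Q$ of pairs $(E,P)$ with $P$ of order $N$. Let $X$ be its compactification and $J$ the Jacobian of $X$. The degree $V$ of $j\colon X\to\mathbb P^1$ satisfies $V\asymp N^2$, and the genus $g_X$ is at most $V$. We put $h(x)=h(j(x))$, which is $0$ at the cusps.

Give $\cO(w):=j^*\cO_{\mathbb P^1}(w)$ the metrics which define $h$. Let $\mu_v$ be the curvature measure of $\cO(1)$ divided by $V$; for finite $v$ it lives on the Berkovich curve. Let $g_v(x,y)$ be the symmetric Green function of $\mu_v$ (cf.\ \cite{Zh}, \cite{Th}). Thus every section $F\ne0$ of $\cO(w)$ over $\C_v$ satisfies
\begin{equation}\label{jensen}
\log\|F(y)\|_v=m_v(F)-g_v(\dv F,y),\qquad m_v(F):=\int\log\|F\|_v\,d\mu_v .
\end{equation}
For $v\nmid N\infty$, the function $g_v$ is the local intersection number on the smooth model, so $g_v\ge0$. Put $g=\sum_vg_v$.

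We map $X(\overline\Q)$ to $J(\overline\Q)\otimes\R$ using a cusp as base point, and write $\pr{\ ,\ }$ for the N\'eron--Tate pairing. By the Manin--Drinfeld theorem, this map commutes with the Galois action and with Hecke correspondences, and it kills $\dv F$ for every section $F$ of $\cO(w)$. For $x\ne y$ we have
\begin{equation}\label{NT}
\pr{x,y}=\frac{h(x)+h(y)-1/2}{V}-g(x,y).
\end{equation}
Indeed, by N\'eron's local decomposition, the symmetric function $\pr{x,y}+g(x,y)$ vanishes on pairs of disjoint divisors of degree zero. It is therefore of the form $f(x)+f(y)$. Applying \eqref{jensen} to a section with divisor $j^*(t)$ gives $f(j^*(t))+Vf(y)=h(t)+h(y)-1/2$, whence $Vf=h-1/4$.

\begin{proposition}\label{green}
There are numbers $\kappa_v\ge0$, zero for $v\nmid N\infty$, such that $g_v\ge-\kappa_v/V$ and $\kappa:=\sum_v\kappa_v\ll\log N$.
\end{proposition}

\begin{proof}
Suppose first that $v\mid p$ and $p^n\,\|\,N$ with $n\ge1$. Choose $N'\ge3$ prime to $p$ with $N\mid p^nN'$, and let $V_0$ be the degree of $j$ on a component of $X(N')$. A component of $X(p^nN')$ has a regular model over $\Z_p^{\rm ur}[\zeta_{p^n}]$ with reduced special fiber. This fiber consists of $r=p^n+p^{n-1}$ Igusa curves, each passing through all the $s=(p-1)V_0/12$ supersingular points \cite[Theorem 13.7.6]{KM}. The map $j$ has the same degree, at most $V_0p^{3n}/r$, on each of them.

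Let a section $F$ of $\cO(w)$ vanish to orders $n_1\le\dots\le n_r$ along these curves. Intersecting $\dv F$ with the first curve gives $s\sum_i(n_i-n_1)\le wV_0p^{3n}/r$. A uniformizer has absolute value $p^{-1/\varphi(p^n)}$, so
$$\log\sup\|F\|_v\le m_v(F)+12\,w\log p .$$
Taking norms extends this inequality to sections over finite extensions, and hence over $\C_v$. It holds on $X$ by pull-back.

Now choose $F$ with $\dv F\ge(wV-g_X)x$. Apply \eqref{jensen} at a point $y$ of the finite support of $\mu_v$, and let $w\to\infty$. Since $g_v(\cdot,y)$ is bounded, we obtain $g_v(x,y)\ge-12\log p/V$. By the minimum principle this holds for every $y$. Thus we may take $\kappa_v=12\log p$.

Suppose next that $v\mid\infty$. Let $\mu_0$ be the Fubini--Study probability measure, and put $\nu=j^*\mu_0=V\mu_v$. The measure $\nu$ is at most a constant times the hyperbolic measure. Selberg's bound $3/16$ for the spectral gap of congruence subgroups \cite{Sel} therefore gives
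\begin{equation}\label{poincare}
\int f^2d\nu\ll\int|\nabla f|^2
\end{equation}
for every Lipschitz function $f$ on $X(\C)$ which vanishes on a set of $\nu$-measure at least $V/2$.

Put $u=g_v(x,\cdot)$, so that $\Delta u=2\pi(\mu_v-\delta_x)$ and $\int u\,d\nu=0$. Let $m$ be a median of $u$, and put $\Lambda=-\min u$ and $\Phi(s)=\nu\{u<m-s\}$. For $s\ge0$ and $\sigma>0$, the function $\min((m-s-u)^+,\sigma)$ has energy at most $2\pi\sigma\Phi(s)/V$. By \eqref{poincare}, we have $\Phi(s+\sigma)\le\Phi(s)/2$ when $\sigma$ is a large constant times $1/V$. Hence $\int_s^\infty\Phi\le1/V$ for some $s\ll\log V/V$.

The function $\phi(t)=\max_{j(y)=t}(m-s-u(y))^+$ on $\mathbb P^1(\C)$ satisfies $\Delta\phi\ge-2\pi\mu_0/V$ and $\int\phi\,d\mu_0\le1/V$. So $\sup\phi\ll1/V$, which gives
$$V\Lambda\le-Vm+O(\log V).$$
On the other hand, $\min((u-m)^+,\sigma)$ has energy at most $2\pi\sigma$, and thus $\nu\{u>m+\sigma\}\ll1/\sigma$. The sum of $u$ over a fiber of $j$ is the Green function of $\mu_0$. This gives the further bound $\nu\{u>m+\sigma\}\ll Ve^{2(V+1)\Lambda-2\sigma}$. Integrating the least of these two bounds and $V$, we get
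$$-Vm=\int(u-m)\,d\nu\ll\log V+\log(1+V\Lambda).$$
Therefore $V\Lambda\ll\log V$.
\end{proof}

By \eqref{NT}, we obtain a form of Mumford's inequality:
\begin{equation}\label{mumford}
\pr{x,y}\le(h(x)+h(y)+\kappa)/V\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{self}
If $j(y)\ne0,1728,\infty$, then $\pr{y,y}\ll h(y)+\log^2N$.
\end{lemma}

\begin{proof}
Put $t=j(y)$ and $\rho_v=c_v\min(1,|t|_v,|t-1728|_v)$, where $c_v=1/(2V)$ for $v\mid6N\infty$ and $c_v=1$ otherwise. We check that $j$ has an analytic section $t'\mapsto y(t')$ through $y$ on the disc $|t'-t|_v<\rho_v$. This is clear for $v\mid\infty$. For $v\nmid6N\infty$, it follows from Abhyankar's lemma, because $j$ is a tame cover over $\Z[1/6N]$.

For the remaining places we use a theorem of Dwork and Robba \cite{DR}: if a monic polynomial of degree $V$ over $\C_v[t']$ is separable at each point of an open disc of radius $\rho$, then its roots are analytic on the concentric open disc of radius $\rho/(2V)$. It applies to the minimal polynomial of the Weber function of $P$, whose roots are distinct for $j\ne0,1728$.

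The minimum principle on the disc and Proposition \ref{green} give
$$g_v(y,y(t'))+\log(|t'-t|_v/\rho_v)\ge-\kappa_v/V,$$
with an additional error $O(1/V)$ if $v\mid\infty$. Subtract this from the formula \eqref{jensen} for $g_v(j^*(t),y(t'))$, let $t'\to t$, and sum over $v$. We obtain
$$g(j^*(t)-y,y)\le2h(y)-\sum_v\log\rho_v+O(1)\ll h(y)+\log^2N.$$
Since $\pr{y,y}=-\pr{j^*(t)-y,y}$, the lemma follows from \eqref{NT}.
\end{proof}

Let $\ell$ be a linear form, defined over $L$, on a space of sections of $\cO(w)$ or of $\cO(w)\boxtimes\cO(w)$. We put $\hgt(\ell)=\sum_v\log\|\ell\|_v$, where $\|\ell\|_v$ is the operator norm over $\C_v$ for the supremum norm.

\begin{lemma}\label{jet}
Let $\mathfrak d$ be an effective divisor on $X$ and $y$ a point, both over $\overline\Q$. Let $\ell$ be the Taylor coefficient of order $\ord_y\mathfrak d$ at $y$, as a form on the sections of $\cO(w)$ vanishing on $\mathfrak d$. Then $\hgt(\ell)\le w(h(y)+\kappa+1)+\pr{\mathfrak d,y}$.
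\end{lemma}

\begin{proof}
We may assume that $\ell(F_0)=1$ for some section $F_0$ over $L$. Write $\dv F_0=\mathfrak d+\mathfrak e$. We have $\ell(F)=(F/F_0)(y)$. Hence \eqref{jensen} and Proposition \ref{green} give
$$\log\|\ell\|_v\le w\kappa_v-m_v(F_0)+g_v(\mathfrak e,y).$$
By \eqref{jensen} and \eqref{NT} at a general point, $\sum_vm_v(F_0)=\sum_{z\in\dv F_0}(h(z)-1/2)/V$. Now evaluate $g(\mathfrak e,y)$ by \eqref{NT}, and use $\pr{\mathfrak e,y}=-\pr{\mathfrak d,y}$ and $h\ge0$.
\end{proof}

\paragraph{Hecke divisors on $X\times X$.}
For $m$ prime to $N$, let $T_m$ be the correspondence sending $(E,P)$ to the sum of the points $(E/\cC,P)$ over the {\it cyclic} subgroups $\cC$ of order $m$. Let $[u]$ be the diamond operator $(E,P)\mapsto(E,uP)$. These correspondences are defined over $\Q$ and commute with each other and with their transposes. We regard them as divisors on $X\times X$, and write $\deg$ for their degree over either factor. Let $\mathcal F$ be the sum of a horizontal and a vertical fiber. For a curve $\Gamma$ of bidegree $(\delta_1,\delta_2)$, put $\delta(\Gamma)=\Gamma\cdot\mathcal F=\delta_1+\delta_2$.

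Fix $R\le N^2$ and a set $I$ of integers in $[1,R]$ prime to $N$. Put $D_I=\sum_{m\in I}T_m$. This divisor is reduced, and $\deg D_I\ll R^2$. We call an irreducible complex curve in $X\times X$ {\it special} if it comes from the graph of an element of $GL_2^+(\Q)$ acting on the upper half plane $\mathfrak H$.

\begin{lemma}\label{special}
If $\Gamma$ is special and $\delta(\Gamma)<V$, then $\Gamma\cdot D_I\ll N^\varepsilon R(N+R)\,\delta(\Gamma)$.
\end{lemma}

\begin{proof}
If $\Gamma$ is a component of $D_I$, then $\Gamma^2\le2\delta_1\delta_2\le\delta(\Gamma)\deg D_I$. So it is enough to count intersections with the components different from $\Gamma$.

{\it Intersections at the cusps.}
Near a cusp of width $W$, the curve $E$ is $\C^\times/q^\Z$, and $z=q^{1/W}$ is a local parameter. The point $P$ is represented by $u$ with $u^W=\zeta q^s$, where $s\in(\Z/W\Z)^\times$ and $\zeta$ has order $N/W$. The cusp determines $(s,\zeta)$ up to inversion of $P$.

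For $m=m_1m_2$, at most $m_2$ subgroups of order $m$ meet the group of roots of unity in exactly $\mu_{m_1}$. Each gives a Puiseux branch $z'=cz^{m_1/m_2}$ of $T_m$, ending at a cusp with invariants $(m_2s,\zeta^{m_1})$. Thus a pair of cusps determines $m_1$ modulo $N/W$ and $m_2$ modulo $W$, up to a common sign. Over such pairs with $m_1m_2\le R$ we have $\sum\min(m_1,m_2)\ll R$. Indeed, the terms with $m_2\le m_1$ give
$$\ll\sum_{m_2\le\sqrt R}m_2\Bigl(1+\frac{RW}{m_2N}\Bigr)\ll R+\Bigl(1+\frac{\sqrt R}W\Bigr)\frac{RW}N\ll R,$$
where $m_2$ runs over two classes modulo $W$. The other terms are symmetric.

The Puiseux branches of $\Gamma$ have the form $z'=c'z^\lambda$. Such a branch contributes at most $\sum m_2\min(\lambda,m_1/m_2)\ll(1+\lambda)R$. The sum of $1+\lambda$ over all branches is $\delta(\Gamma)$ times the number of cusps, and there are $O(N^{1+\varepsilon})$ cusps. The total is $O(N^{1+\varepsilon}R\,\delta(\Gamma))$.

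{\it Intersections in $Y\times Y$.}
The points of $\Gamma$ are the pairs $((\R^2/\Lambda,P),(\R^2/\Lambda',P'))$. Here the lattices $\Lambda,\Lambda'\subset\Q^2$ and the points $P,P'$ are fixed, and the complex structure on $\R^2$ varies in $\mathfrak H$. After scaling and a change of basis, we may assume $\Lambda+\Z P=\Z^2$ and $\Lambda'=\Z\oplus e\Z$. The stabilizer $\Sigma\subset SL_2(\Z)$ of these data has index $2V\delta_1$. In particular $e\le2V^2$.

The matrices $\phi\in M_2(\Q)$ with $\phi\Lambda\subset\Lambda'$ and $\phi P=P'$ form a coset $\mathcal A\subset N^{-1}M_2(\Z)$ of $\mathrm{Hom}(\Z^2,\Lambda')$. A branch of $D_I$ through a point of $\Gamma$ is given by a holomorphic $\phi\in\mathcal A$ of degree $N\det\phi/e\le R$. If the branch is not part of $\Gamma$, then $\phi$ is not scalar. It is then elliptic, and determines the complex structure. The intersection is transversal, because the graphs of two distinct automorphisms of $\mathfrak H$ are nowhere tangent.

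Put $r=R/N$ and $\beta=\sqrt{er}$. We must count the $\Sigma$-conjugacy classes of elliptic $\phi\in\mathcal A$ with $\det\phi\le\beta^2$. Their number is at most $2V\delta_1\sum_\phi p(\phi)$. Here $\phi$ runs over $SL_2(\Z)$-conjugacy classes, and $p(\phi)$ is the proportion of $k\in\Sigma\backslash SL_2(\Z)$ with $k\phi k^{-1}\in\mathcal A$. It suffices to prove
\begin{equation}\label{prob}
\sum_\phi p(\phi)\ll N^\varepsilon(r+r^2).
\end{equation}

A matrix $\phi$ is determined by its trace and the binary quadratic form $[\phi_{21},\phi_{22}-\phi_{11},-\phi_{12}]$. Write this form as $(c/q)f$, where $f=[f_1,f_2,f_3]$ is primitive integral and $c,q$ are coprime positive integers. On $\mathcal A$, the denominator $q$ is a fixed divisor of $N$. The discriminant of $f$ lies in $[-4\beta^2q^2/c^2,-1]$, so $c\le2\beta q$.

Fix $c$, and put $c_1=\gcd(c,e)$ and $Q=qe/c_1$. On $\mathcal A$ the first row is fixed modulo $1$ and the second row modulo $e$. Since $cf_2=q(2\phi_{22}-\mathrm{tr}\,\phi)$, the trace is fixed modulo $c_1$. It therefore takes $O(1+\beta/c_1)$ values.

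Fix the trace also. Then $f_1,f_2$ are fixed modulo $Q$, and $f_3$ is fixed modulo $q$. Put $\gamma=\gcd(f_1,e/c_1)$. The discriminant is fixed modulo $q\gamma$, so it takes $O(1+\beta^2q/(c^2\gamma))$ values. For each value there are $O(N^\varepsilon\beta q/c)$ classes of forms, and at most $4\gamma$ possibilities for $f$ modulo $Q$.

The stabilizer of a primitive form in $SL_2(\Z/Q\Z)$ has order $O(Q^{1+\varepsilon})$. To see this, work modulo a prime power $p^n$ and assume that $f_1$ is a unit. There are $O(p^n)$ choices for the first column and then $O(1)$ for the second. It follows that $p(\phi)\ll N^\varepsilon\gamma/Q^2$.

Up to a factor $N^{2\varepsilon}$, the contribution of $c$ to \eqref{prob} is thus
$$\ll\Bigl(1+\frac\beta{c_1}\Bigr)\Bigl(1+\frac{\beta^2q}{c^2\gamma}\Bigr)\frac{\beta q}c\,\frac{\gamma c_1^2}{q^2e^2}
\le\Bigl(1+\frac\beta{c_1}\Bigr)\frac\beta c\Bigl(\frac{c_1}{qe}+\frac{\beta^2}{e^2}\Bigr)\ll\frac{r+r^2}c .$$
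Here we used $\gamma\le e/c_1$ and $c_1\le c\le2\beta q$. Summing over $c$ proves \eqref{prob}.
\end{proof}

\begin{proposition}\label{nef}
The class $a\mathcal F-D_I$ is nef for some $a\ll N^\varepsilon R(N+R)$.
\end{proposition}

\begin{proof}
The class is defined over $\Q$, so we may test it on $\Q$-irreducible curves $\Gamma$. Fibers only require $a\ge\deg D_I$. Assume that $\Gamma$ is not a union of fibers.

Let $\gamma\in\mathrm{End}_\Q(J)$ be induced by $\Gamma$, and put
$$\|\Gamma\|^2=\mathrm{Tr}(\gamma\gamma^*\mid H^1(X(\C),\C))=2\delta_1\delta_2-\Gamma^2 .$$
The Cauchy--Schwarz inequality gives $\Gamma\cdot D_I\le\delta(\Gamma)\deg D_I+\|\Gamma\|\,\|D_I\|$. By adjunction, every reduced curve $\Gamma'$ satisfies
\begin{equation}\label{adj}
\Gamma'^2\ge-2V\delta(\Gamma').
\end{equation}
Hence $\|D_I\|\ll R(N+R)$, and $\|\Gamma\|\ll\delta(\Gamma)$ if $\delta(\Gamma)\ge V$. In view of Lemma \ref{special}, it remains to prove that $\|\Gamma\|\ll\delta(\Gamma)\log^4N$ when $\delta(\Gamma)<V$ and the components of $\Gamma$ are not special.

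Let $\Gamma^\circ$ be the normalization of $\Gamma\cap(Y\times Y)$. Under either projection, the fundamental group of a component of $\Gamma^\circ(\C)$ maps to a subgroup of index less than $V$ in $\Gamma_1(N)$. This subgroup is dense in $SL_2(\Z_\ell)$ for all but $O(\log N)$ primes $\ell$. Choose such a prime $\ell\nmid N$ for both projections, with $\ell\ll\log^2N$. Let $m$ be $\ell$ or $\ell^2$.

We claim that $\Gamma\not\subset(T_m\times T_m)\Gamma$. Suppose otherwise. Consider the finite \'etale cover of $\Gamma^\circ$ which classifies cyclic subgroups $\cC_1,\cC_2$ of order $m$ of the two elliptic curves. Let $\Gamma^+$ be the union of its components on which the pair of quotients lies in $\Gamma$. Then $\Gamma^+$ is non-empty and defined over $\Q$. By the choice of $\ell$, the cover classifying $\cC_1$ alone is $\Q$-irreducible, so $\Gamma^+$ maps onto it.

Consider the finite set of $x\in Y(\C)$ above which some branch of $\Gamma$ is ramified for the first projection, or has a cusp as its second coordinate. Hecke correspondences are \'etale over $Y$ and preserve cusps. So the surjectivity just proved shows that this set is stable under $T_m$. All $T_m$-orbits in $Y(\C)$ are infinite, and hence the set is empty. By symmetry, both projections $\Gamma^\circ\to Y$ are finite \'etale. Each component of $\Gamma$ therefore comes from an automorphism of $\mathfrak H$ which commensurates $\Gamma_1(N)$. It is thus special, a contradiction.

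Consequently $\Gamma\cdot(T_m\times T_m)\Gamma\ge0$. The operator $T_m$ is central in $\mathrm{End}_\Q(J)$. Indeed, $J$ is isogenous to a product of powers of the pairwise non-isogenous simple varieties $A_f$ attached to newforms, and $\mathrm{End}_\Q(A_f)\otimes\Q$ is the Hecke field \cite{Ri2}. The inequality therefore reads
$$\mathrm{Tr}(T_mT_m^*\gamma\gamma^*)\le2(\deg T_m)^2\delta_1\delta_2 .$$
The relation $T_{\ell^2}=T_\ell^2-(\ell+1)[\ell]$ shows that every eigenvalue of $T_\ell T_\ell^*+T_{\ell^2}T_{\ell^2}^*$ is at least $1$. Adding the inequalities for the two values of $m$, we obtain $\|\Gamma\|\ll\ell^2\delta(\Gamma)$.
\end{proof}

We now deduce a lower bound for N\'eron--Tate pairings, on average over a finite set of pairs.

\begin{proposition}\label{key}
Let $U\subset(\Z/N\Z)^\times/\{\pm1\}$ and $D=\sum_{u\in U}[u]D_I$. Suppose that $a_0\mathcal F-D$ is nef. Let $H\ge\log^2N$, and let $Z$ be a finite set of pairs of non-CM points of $Y(\overline\Q)$ of height at most $H$. Suppose that $Z$ has at most $s_1$ distinct first coordinates, each occurring at most $s_2$ times. If $0<2\theta_1\le\min(1,\theta_2)$ and $a>a_0+\theta_1s_1+\theta_2s_2$ is an integer, then
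$$-\sum_{(x,y)\in Z}\pr{Dx,y}\le O\Bigl(\sharp Z\,\Bigl(\theta_2+\frac aV\Bigr)H+\Bigl(V\deg D+\frac{a^3}V\Bigr)\frac{\log^2N}{\theta_1\theta_2}\Bigr).$$
\end{proposition}

\begin{proof}
The divisor $D$ is reduced, and so is $Dx$ for non-CM $x$. Also $a_0\ge\deg D$. Let $k$ be a large multiple of $V$, and put $w=ak/V$. All other data stay fixed as $k\to\infty$. Let $\mathcal E_0$ be the space of sections of $\cO(w)\boxtimes\cO(w)$, and $\mathcal E$ the subspace of those vanishing on $kD$. Put $n=\dim\mathcal E_0\le a^2k^2$.

Suppose that $\ell_1,\dots,\ell_n$ are non-zero linear forms, each defined on the common kernel in $\mathcal E_0$ of the preceding ones. Then
\begin{equation}\label{slope}
\sum_{i=1}^n\hgt(\ell_i)\ge-c\,k^2\log k
\end{equation}
with $c$ independent of $k$. To see this, note that $\bigoplus_wH^0(X,\cO(w))$ is a finite module over the homogeneous coordinate ring of $\mathbb P^1$. Multiplying fixed generators by monomials, we find a basis $(e_i)$ of $\mathcal E_0$ whose norms are bounded independently of $k$, and by $1$ outside a fixed finite set of places. The number $\det(\ell_i(e_{i'}))$ is non-zero and does not depend on how the $\ell_i$ are extended to $\mathcal E_0$. At each place we can extend them with an arbitrarily small increase in norm. The product formula now gives \eqref{slope}.

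We choose the forms in three groups. We write $f$ for a local equation of $D$.

{\it First group: from $\mathcal E_0$ to $\mathcal E$.}
Suppose that the current kernel strictly contains $\mathcal E$. Let $k'<k$ be the largest integer such that all its elements vanish on $k'D$. We can choose $(x,y)\in D$ such that $j(x)$ is a root of unity, $Dx$ is reduced, $j(y)\ne0,1728$, and the form $F\mapsto(F/f^{k'})(x,y)$ is non-zero on the kernel. Indeed, the points satisfying the first three conditions are Zariski dense in $D$. This form vanishes on $\mathcal E$.

An isogeny of degree $m$ changes the Faltings height by at most $\frac12\log m$. So all points of $Dx$ have height $O(\log N)$. Apply Lemma \ref{jet} to $F(x,\cdot)$ and $\mathfrak d=k'Dx$, and then use \eqref{mumford} and Lemma \ref{self}. The height of the form is $O((w+k)\log^2N)$.

By Riemann--Roch and \eqref{adj}, the codimension of $\mathcal E$ is $O((a+V)k^2\deg D)$. Hence the first group contributes at most $O((V\deg D+a^3/V)k^3\log^2N)$ to \eqref{slope}.

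{\it Second group: jets at $Z$.}
Put $i_0=\lfloor\theta_1k\rfloor$ and $l_0=\lfloor\theta_2k\rfloor$. At each $(x,y)\in Z$, take the Taylor coefficients $\ell_{i,l}$ of $F/f^k$ of bidegree $(i,l)$, for $i<i_0$ and $i+l<l_0$, in lexicographic order.

These forms are linearly independent on $\mathcal E$. Indeed, $\mathcal E$ is the space of sections of a line bundle of class $k(a\mathcal F-D)$. By Kodaira vanishing, it maps onto the sections over the divisor $i_0\sum_x\{x\}\times X$, where $x$ runs over the first coordinates. On each fiber, the bundle has degree $k(a-\deg D)>l_0s_2+2g_X$. So all the coefficients with $i<i_0$ and $l<l_0$ can be prescribed.

We estimate the height of $\ell_{i,l}$. Let $F\in\mathcal E$ be killed by the preceding forms. Let $F_{i'}$ be its Taylor coefficient of order $i'$ at $x$ in the first variable; this is a section of $\cO(w)$ in the second variable. It vanishes on $(k-i')Dx$. Put $\mu=\ord_yDx\in\{0,1\}$. Expand $F=f^k\cdot(F/f^k)$, noting that the coefficient of order $b$ of $f^k$ vanishes at $y$ to order at least $\mu k-b$. We find
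$$\ord_yF_{i'}\ge\mu k+l_0-i'>\mu k+l\quad(i'<i),\qquad\ord_yF_i\ge\mu k+l.$$
Moreover, the coefficient of order $\mu k+l$ of $F_i$ is a fixed non-zero multiple of $\ell_{i,l}(F)$.

At each place, extend the coefficient of order $i$ at $x$ from $H^0(\cO(w)(-ix))$ to $H^0(\cO(w))$, with an arbitrarily small increase in norm. Applied to the first variable of $F$, the extension gives $F_i$ plus a linear combination of the $F_{i'}$ with $i'<i$. This section vanishes on $(k-i)Dx+(\mu i+l)y$. Its coefficient of order $\mu k+l$ at $y$ is the same as that of $F_i$. Two applications of Lemma \ref{jet} therefore give
$$\hgt(\ell_{i,l})\le2w(H+\kappa+1)+i\pr{x,x}+(\mu i+l)\pr{y,y}+(k-i)\pr{Dx,y}.$$
By Lemma \ref{self}, this is at most $(k-i)\pr{Dx,y}+O((\theta_2+a/V)kH)$.

{\it Third group.}
We complete the list with evaluations at points $(x,y)$ for which $j(x)$ and $j(y)$ are roots of unity. Each has height $O(w)$, so together they contribute $O(a^3k^3/V)$.

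The set of indices $(i,l)$ is the same at all points of $Z$. It has $\asymp\theta_1\theta_2k^2$ elements, and $k/2\le k-i\le k$. Insert the three estimates in \eqref{slope}, divide by $\sum_{(i,l)}(k-i)$, and let $k\to\infty$.
\end{proof}

Our last tool is the relation satisfied by rational points of $J$. Fix a smooth non-increasing function $\omega$ on $[0,\infty)$ which is $1$ near $0$ and $0$ on $[1,\infty)$. Put $c(m)=\omega(m/N^{1+\eta})/m$.

\begin{lemma}\label{kato}
The operator $\sum_{(m,N)=1}c(m)T_m$ has norm $o(1)$ on $J(\Q)\otimes\R$.
\end{lemma}

\begin{proof}
The operator is normal, so it suffices to bound its eigenvalues. By Kato \cite[Corollary 14.3]{Ka}, together with Shimura's theorem on conjugates of $L$-values \cite{Sh}, the group $A_f(\Q)$ is finite whenever $L(f,1)\neq0$. Thus every system of eigenvalues on $J(\Q)\otimes\C$ belongs to a newform $f$ of weight two and level dividing $N$ with $L(f,1)=0$.

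Let $\chi$ be the character of $f$. The Dirichlet series of the eigenvalues of the $T_m$ is $L^{(N)}(f,s)/L^{(N)}(\chi,2s)$, where the Euler factors at primes dividing $N$ are omitted. The eigenvalue in question is therefore
$$\frac1{2\pi i}\int_{(2)}\frac{L^{(N)}(f,1+s)}{L^{(N)}(\chi,2+2s)}\,N^{(1+\eta)s}\,\tilde\omega(s)\,ds .$$
The Mellin transform $\tilde\omega$ decays rapidly on vertical lines. Its only pole is simple and lies at $s=0$, where it is cancelled by $L(f,1)=0$. Move the line to $\mathrm{Re}\,s=-1/2+\varepsilon$. By the convexity bound, the integral is $O(N^{1/2+\varepsilon+(1+\eta)(\varepsilon-1/2)})$. This is $o(1)$ when $\varepsilon$ is small in terms of $\eta$.
\end{proof}

\subsection{Proof of the main theorem}

We first reduce the results of the introduction to the following statement.

\begin{proposition}\label{Main'}
Suppose that $E$ has a $K$-rational point of order $N$ and a $K$-rational cyclic subgroup $\cC$ of order $n$, where $n\mid N^2$. Then $n\ll d^{2+\varepsilon}$.
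\end{proposition}

\begin{proof}[Proof of Theorem \ref{Level}]
Put $E'=E/\mu_M$. The kernel of the dual isogeny $E'\to E$ is $\Z/M\Z$, and $\Z/N\Z$ embeds in $E'$. So $E'(K)$ has a point of order $\mathrm{lcm}(M,N)$. The composite $E'\to E\to E/(\Z/N\Z)$ is cyclic of degree $MN$, since $\mu_M$ and $\Z/N\Z$ intersect trivially. Apply Proposition \ref{Main'} to $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We use inertia groups as in \cite{Ri1}. For $p\in S$, let $I_p$ be an inertia group at the given place, and $\chi_p$ the $p$-adic cyclotomic character. The group $G=\mathrm{Gal}(K(\mu_{S^\infty})/K)$ is $\prod_{p\in S}\Z_p^\times$, and $I_p$ maps onto the factor $\Z_p^\times$.

Let $\cT\ne0$ be a finite Galois-stable $p$-subgroup of $E(K(\mu_{S^\infty}))$. The reduction at the given place is not supersingular. Otherwise $I_p$ would act irreducibly on $E[p]$ through a group of order $p^2-1$ \cite[Proposition 12]{Ser}, and no such group is a quotient of $\Z_p^\times$. Hence $E[p^\infty]$ has a divisible subgroup $\Omega$ of corank one such that $I_p$ acts by $\chi_p$ on $\Omega$ and trivially on the quotient.

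Choose $\sigma\in I_p$ with $\chi_p(\sigma)=-1$. Put $\cT_\pm=(\sigma\pm1)\cT$ and $\cT_0=\cT_+\cap\cT_-$. These groups are cyclic, and they are Galois-stable since $G$ is abelian. We have
$$\cT_-\subset\Omega,\qquad2(\cT_+\cap\Omega)=0,\qquad2\cT\subset\cT_++\cT_- .$$
Consider $E/\cT_-\to E/\cT_0\to E/\cT_+$, where the first map is dual to the projection. This isogeny is cyclic. Its degree $p^c$ equals $\sharp\cT$ for odd $p$, and is at least $\sharp\cT/8$ for $p=2$. Let $\psi$ be the character modulo $p^c$ giving the Galois action on its kernel.

The kernel is an extension of $\cT_+/\cT_0$ by the Cartier dual of $\cT_-/\cT_0$. One of these two groups has order at least $p^e$, where $e=\lceil c/2\rceil$. Thus $\psi$ modulo $p^e$ factors through $G$. It is trivial on $I_p$, except that for $p=2$ this holds modulo $2^{e-1}$. For $p'\in S\smallsetminus\{p\}$, semistability gives $(\psi-1)^2=0$ on $I_{p'}$, so $\psi\equiv1\pmod{p^e}$ there. Therefore the kernel contains a $K$-rational point of order $p^e$ for odd $p$, and of order at least $2^{e-1}$ for $p=2$.

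Now take any finite Galois-stable $S$-primary subgroup, and carry out this construction on all its primary parts at once. Shrink the $2$-part of the kernel by index at most $4$. Proposition \ref{Main'} then applies, with $n$ at least $1/32$ of the order of the subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Part (1) is the case where $S$ consists of all primes. For (2), put $\cT=E(K(\sqrt[p^\infty]{K}))[p^k]$ and $\mathcal H=\mathrm{Gal}(K(\sqrt[p^\infty]{K})/K(\mu_{p^\infty}))$. The group $\mathcal H$ is abelian and pro-$p$, and conjugation acts on it by $\chi_p$. We may assume $\cT\ne0$. Then the reduction is not supersingular, as above.

Choose $\sigma\in I_p$ such that $u=\chi_p(\sigma)$ is a primitive root modulo $p$. The eigenvalues of $\sigma$ on $\cT$ lie in $\{1,u\}$, and both eigenspaces are cyclic. Since $p\ge5$, we have $u^{-1}\not\equiv1,u\pmod p$.

The group $\cT'=(\cT/\cT^{\mathcal H})^{\mathcal H}$ embeds in $\mathrm{Hom}(\mathcal H,\cT^{\mathcal H})$, so its only eigenvalue is $1$. The $\mathcal H$-invariants of $(\cT/\cT^{\mathcal H})/\cT'$ embed in $\mathrm{Hom}(\mathcal H,\cT')$, where the only eigenvalue is $u^{-1}$, so they vanish. Hence $\cT/\cT^{\mathcal H}=\cT'$. This group is cyclic and is killed by $\sharp\cT^{\mathcal H}$. Thus $\sharp\cT\le(\sharp\cT^{\mathcal H})^2$, and Theorem \ref{Main} applies.
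\end{proof}

\begin{proof}[Proof of Proposition \ref{Main'}]
After an extension of degree at most $24$, we may assume $5\mid N$. We may also assume $n\ge N$, replacing $\cC$ by the group generated by the rational point if necessary. Fix a small $\eta>0$. If $N$ is bounded or $d>N^{1-3\eta}$, the result follows from $n\le N^2$. So assume that $N$ is large and $d\le N^{1-3\eta}$.

\begin{claim}\label{claim}
If $N$ is a large multiple of $5$, then every point of $Y_1(N)$ of degree $d\le N^{1-3\eta}$ has height at most $dN^{1+11\eta}$.
\end{claim}

Let us first deduce the proposition from this claim. By Lemma \ref{weight}, the places at which $a_v|_\cC$ has order less than $n^{1-\eta}$ contribute $o(h(E))$ to $\sum_vh_v$. By Lemma \ref{spread}, there is therefore a place $v\nmid N\infty$ of $K$ with $h_v>0$ at which $a_v|_\cC$ has order $W\ge n^{1-\eta}$.

Over $K_v$, the curve $E$ is a quadratic twist of a Tate curve, and $\cC$ is Galois-stable in this Tate curve too. Inertia multiplies a generator of $\cC$ by all roots of unity of order dividing $W/\gcd(W,\ord_vq)$. These lie in the kernel of $a_v|_\cC$, which has order $n/W$. So $\ord_vq\ge W^2/n\ge n^{1-2\eta}$. Lemma \ref{spread} (1) and Claim \ref{claim} now give
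$$\frac{n^{1-2\eta}}d\ll\frac{h(E)}N\le dN^{11\eta}.$$
Hence $n^{1-13\eta}\ll d^2$, as desired.

It remains to prove Claim \ref{claim}. Let $\cX$ be the set of the $d$ conjugates of the point. Suppose that their common height $H$ exceeds $dN^{1+11\eta}$. By Lemma \ref{spread}, they are not CM points. We also write $\cX$ for their sum in $J(\Q)\otimes\R$.

Let $A$ be the group of diamond operators $[u]$ with $u\equiv1\pmod5$. It has order $\varphi(N)/4$ and acts freely on $Y$. Let $B$ be the stabilizer of $\cX$ in $A$, and put $b=\sharp B\le d$. Distinct translates of $\cX$ under $A$ are disjoint.

\medskip
{\it Step 1: for $x\in\cX$, we have $\sum_{u\in B}\pr{ux,x}\ge(1/30-o(1))H$.}

Consider the map $X\to X_1(5)$ given by $(E,P)\mapsto(E,(N/5)P)$. Its fiber $\mathfrak f$ through $x=(E,P)$ consists of $V/12$ points of height $H$, and contains $Bx$. Its class in $J(\overline\Q)\otimes\R$ is zero, since $X_1(5)$ has genus zero. By \eqref{NT} and Proposition \ref{green},
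$$\sum_{u\in B}\pr{ux,x}\ \ge\sum_{v\nmid N\infty}\ \sum_{x'\in\mathfrak f\smallsetminus Bx}g_v(x',x)-\frac H6-\kappa .$$

Let $v\nmid N\infty$ be a place with $h_v>0$ at which $a_v(P)$ has order $W\ge N^{3/4}$. Write $q=z^W$ and $P=\zeta_0z^s$, with $\zeta_0$ a root of unity and $s$ prime to $W$. For $\zeta\in\mu_{\gcd(W,N/5)}$, the point $x'=(E,\zeta P)$ lies in $\mathfrak f$. It is obtained from $x$ by multiplying $z$ by a root of unity. Since the Tate curve is defined over $\Z[[q]]$, the two points are congruent modulo $z$. Thus $g_v(x',x)\ge h_v/W$.

There are at least $W/5$ such points. If $x'\in Bx$, then $\zeta$ is a multiple of $P$, and this happens for at most $N/W$ of them. So the inner sum is at least $(1/5-N^{-1/2})h_v$. Step 1 follows from Lemma \ref{spread} (2).

\medskip
{\it Step 2: the remaining pairings are not very negative.} We consider two cases.
\begin{itemize}
\item[(I)] $R=1$, $I=\{1\}$, and $Z_0$ is the set of $(x,y)\in\cX\times\cX$ with $y\notin Bx$.
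\item[(II)] $R$ is an integer with $2\le R\le N^{1+\eta}$, $I$ is the set of integers in $[2,R]$ prime to $N$, and $Z_0=\cX\times\cX$.
\end{itemize}
In both cases we show
\begin{equation}\label{cross}
\sum_{(x,y)\in Z_0}\pr{D_Ix,y}\ge-O(N^{-\eta}RdH).
\end{equation}

Choose $U\subset B$ with $\sharp U=\lceil b/R\rceil$, and put $Q=R\,\sharp U$. Then $\max(b,R)\le Q\le2N^{1+\eta}$. We apply Proposition \ref{key} to $D=\sum_{u\in U}uD_I$ and to the union $Z$ of the diagonal translates of $Z_0$ under $A$. We may take $s_1=d\,\sharp A/b$ and $s_2=d$. Put
$$\theta_1=\frac{N^{-\eta}b}{2d},\qquad\theta_2=\frac{N^{-\eta}Q}d .$$
Then $\theta_1s_1\le N$ and $\theta_2s_2\le Q$. By Proposition \ref{nef}, applied to each $uD_I$, we may take $a\asymp QN^{1+2\eta}$. Since $d\le N^{1-3\eta}$ and $\deg D\ll QR$, we have
$$a/V\ll\theta_2,\qquad V\deg D+a^3/V\ll Q^2N^{2+7\eta}.$$

The diamond operators are isometries which commute with $D_I$. The set $Z_0$ is stable under $B$ in each variable. Hence
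$$\sum_{Z}\pr{Dx,y}=\frac{\sharp A\,\sharp U}b\sum_{Z_0}\pr{D_Ix,y},\qquad\sharp Z\le\frac{\sharp A}b\,d^2 .$$
Proposition \ref{key} now gives
$$-\sum_{Z_0}\pr{D_Ix,y}\le O\Bigl(N^{-\eta}RdH+\frac{Rd^2N^{2+9\eta}\log^2N}{\sharp A}\Bigr).$$
The second term is $O(Rd^2N^{1+10\eta})$. Since $H>dN^{1+11\eta}$, this proves \eqref{cross}.

\medskip
{\it Step 3: conclusion.} Step 1 and case (I) of \eqref{cross} show that
$$\pr{\cX,\cX}\ge(1/30-o(1))\,dH .$$
The coefficients $c(m)$ are non-increasing, and $\sum_R(c(R)-c(R+1))R\ll\log N$. So partial summation and case (II) give
$$\sum_{m\ge2,\ (m,N)=1}c(m)\pr{T_m\cX,\cX}\ge-O(N^{-\eta}dH\log N).$$
By Lemma \ref{kato} and $c(1)=1$, the left side equals $-(1+o(1))\pr{\cX,\cX}$. Thus $\pr{\cX,\cX}=o(dH)$, which is a contradiction for large $N$. This proves Claim \ref{claim}, and with it Proposition \ref{Main'}.
\end{proof}

We close by stating what the method leaves open.

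\begin{remark}
(1) By the Weil pairing, $E(K)_\tors$ is of the form $\mu_M\times\Z/N\Z$. So Theorem \ref{Level} gives $\sharp E(K)_\tors\ll d^{2+\varepsilon}$ for every $E$. For this smaller group the expected exponent is $1$, and we do not reach it. For a point of prime order $N$ and no further isogeny, our two estimates leave open the heights between about $N^2/d$ and $Nd$. For the same reason, we do not expect the exponent $4$ in Corollary \ref{Cor} (2) to be optimal.

\noindent
(2) The hypothesis on $S$ is used only to identify the characters of inertia in the proof of Theorem \ref{Main}. We do not know whether $\sharp E(K(\mu_\infty))_\tors\ll d^{2+\varepsilon}$ holds without it.

\noindent
(3) The proof depends on the Jacobian of the modular curve, and it gives no bound for general abelian varieties of higher dimension.
\end{remark}

\end{document}
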